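\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\ddb}{\tfrac{i}{2}\partial\overline{\partial}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newcounter{mtheorem}
\newtheorem{mtheorem}[mtheorem]{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\title[A Schwarz Lemma for Scalar Curvature]{A Schwarz Lemma and a Second Order Estimate for K\"ahler Metrics with Scalar Curvature Bounded Below}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a lower bound for the scalar curvature of a K\"ahler metric controls the metric pointwise in terms of its volume form, in every dimension. On an asymptotically Euclidean K\"ahler manifold with nonnegative scalar curvature, the blow-down map to $\CC^n$ does not increase volumes in real codimension two. On a compact K\"ahler manifold, the metrics in a fixed class with scalar curvature bounded below and volume form bounded above are uniformly equivalent, and their potentials are bounded in $C^{1,1}$. Thus the second order estimate of Chen and Cheng needs no upper bound on the scalar curvature once the volume form is bounded. Both results come from a two-point maximum principle. As an application, the ADM mass gives a sharp bound for the size of the region where the metric is not close to the Euclidean one.
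\end{abstract}

\maketitle

\section{Introduction and Statement of Main Theorems}

The Burns metric is a complete scalar-flat K\"ahler metric on the blow-up of $\CC^2$ at the origin \cite{LeBrun}. Away from the exceptional curve its K\"ahler form is
\[
\omega=\ddb\big(|z|^2+\log|z|^2\big).
\]
Its eigenvalues with respect to the Euclidean form $\omega_0=\ddb|z|^2$ are $1$ and $1+|z|^{-2}$. So $\omega\geq\omega_0$, although the Ricci curvature has a negative eigenvalue at every point.

The classical Schwarz lemmas do not explain this inequality. Those of Lu and Yau \cite{Lu,YauS} compare metrics under a lower bound for the Ricci curvature, while a lower bound for the scalar curvature compares only volume forms. Ni's intermediate versions \cite{Ni} need bounds on partial traces of the curvature tensor. This paper addresses the problem of whether the scalar curvature alone controls more than the volume form. It does, and the first result says exactly how much.

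Let $(X,g,\omega)$ be a connected K\"ahler manifold of complex dimension $n\geq2$. We call it \emph{asymptotically Euclidean} (AE) if there is a proper holomorphic map $\pi:X\to\CC^n$, biholomorphic outside compact sets, such that in the coordinates given by $\pi$,
\begin{equation}\label{decay}
|g-g_0|+|z|\,|\nabla_0 g|=O(|z|^{-\tau})\qquad\text{for some }\tau>0.
\end{equation}
Hein and LeBrun \cite{HL} constructed such a map from the Riemannian fall-off conditions. We take it as part of the definition. Write $R$ for the scalar curvature and $f=\omega^n/\pi^*\omega_0^n$.

\begin{mtheorem}[Schwarz lemma]\label{A}
Let $X$ be an AE K\"ahler manifold with $R\geq0$. Then $f\geq1$ and $\omega\leq f\,\pi^*\omega_0$ wherever $f$ is finite, and
\[
\omega^{n-1}\geq\pi^*\omega_0^{n-1}\qquad\text{on }X.
\]
In particular, $\pi$ does not increase the volume of any real submanifold of dimension at least $2n-2$. If $n=2$, then $\pi$ does not increase distances.
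\end{mtheorem}

The constant is sharp, and for $n\geq3$ so is the dimension $2n-2$ (Example \ref{sharp}). The positive mass theorem and the Penrose inequality of \cite{HL} bound the volumes of the compact divisors in $X$ from above. Theorem \ref{A} is a pointwise lower bound for the volume element of every complex hypersurface.

On a compact K\"ahler manifold the same problem takes the form of an a priori estimate. Let $\omega=\omega_0+\ddb\varphi$ and $\omega^n=f\omega_0^n$, where $\omega_0$ is now a fixed K\"ahler form. The second order estimate of Aubin and Yau \cite{Aubin,Yau} bounds $\omega$ in terms of second derivatives of $f$. Chen and He \cite{CH} reduced this to a $W^{1,p}$ bound for $\log f$ with $p>2n$. Some condition on $f$ beyond bounds is needed, as the local examples of Wang \cite{Wang} show. Chen and Cheng \cite{CC1,CC2} proved that $\omega$ is uniformly equivalent to $\omega_0$ when the entropy and $|R|$ are bounded. Their proof bounds the gradient of $\log f$ by an integral iteration. A lower bound for $R$ makes $\log f$ only a supersolution, and bounded supersolutions have no modulus of continuity. To our knowledge it has remained open whether the estimate survives in this situation.

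\begin{mtheorem}[second order estimate]\label{B}
Let $(X,\omega_0)$ be a compact K\"ahler manifold of dimension $n$. Let $\omega=\omega_0+\ddb\varphi$ be a K\"ahler form with $R\geq-K$.
\begin{enumerate}
\item[(i)] For every $\beta>2$ there is a constant $C=C(X,\omega_0,\beta,K,\osc\varphi)$ such that, at every point,
\[
f\geq C^{-1},\qquad |\nabla_0^2\varphi|_{\omega_0}\leq Cf^{\beta}.
\]
\item[(ii)] If $f\leq\Lambda$, there is a constant $C=C(X,\omega_0,K,\Lambda)$ such that
\[
C^{-1}\omega_0\leq\omega\leq C\omega_0,\qquad |\nabla_0^2\varphi|_{\omega_0}\leq C.
\]
\end{enumerate}
\end{mtheorem}

Here $\nabla_0^2\varphi$ is the full real Hessian. We do not know whether the exponent in (i) can be lowered to $1$, as in Theorem \ref{A}.

Theorem \ref{A} also gives a pointwise form of the stability of the positive mass theorem. When $\tau>n-1$ and $R\in L^1$, the ADM mass is
\begin{equation}\label{mass}
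\m=\frac{1}{2(2n-1)|S^{2n-1}|}\lim_{r\to\infty}\int_{|z|=r}(g_{ij,i}-g_{ii,j})\frac{x^j}{r}\,dA_0 .
\end{equation}
Klemmensen \cite{Kl} proved that AE K\"ahler manifolds with $R\geq0$ and $\m\to0$ converge to $\CC^n$ in the pointed Gromov--Hausdorff sense after small sets are removed. Merkel \cite{Me} showed that Gromov--Hausdorff stability itself fails.

\begin{mtheorem}\label{C}
Let $X$ be an AE K\"ahler manifold with $\tau>n-1$ and $0\leq R\in L^1$. For each $t>0$ there is a compact set $\Omega_t\subset\CC^n$, whose Euclidean volume is at most that of the ball of radius
\[
\left(\frac{(2n-1)\,\m}{(n-1)\,t}\right)^{\frac1{2n-2}},
\]
such that $e^{-(n-2)t}\pi^*\omega_0\leq\omega\leq e^t\pi^*\omega_0$ outside $\pi^{-1}(\Omega_t)$.
\end{mtheorem}

The proofs rest on one inequality. For a local potential $\Phi$ of $\omega$ we compare
\[
\Phi(y)-\Phi(x)-\nabla\Phi(x)\cdot(y-x)\qquad\text{with}\qquad f(x)|y-x|^2 .
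\]
The only second derivative of $f$ that enters the maximum principle for this pair is $\Delta\log f=-R$. The form of the comparison is that of Andrews' non-collapsing estimate for mean curvature flow \cite{An}, with the volume density in place of the mean curvature. Moving the two points by a reflection and perturbing the modulus are familiar from \cite{LR,IL,AC}. Real Hessian bounds for the Monge--Amp\`ere equation with smooth right side were obtained by Chu, Tosatti and Weinkove \cite{CTW}. The new step is a motion of $y$ that keeps the complex determinant of the frame fixed and cancels all terms transverse to the complex line through $x$ and $y$.

\section{Preliminaries on Potentials}

\subsection{Notation}
Identify $\CC^n$ with $\RR^{2n}$, with complex structure $J$. A dot and $\nabla$ denote the Euclidean product and gradient. For a smooth strictly plurisubharmonic function $\Phi$, put
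\[
S=\tfrac12\nabla^2\Phi,\qquad g(v,v')=\tfrac12\big(S(v,v')+S(Jv,Jv')\big),\qquad F=\log\det(\Phi_{j\bar k}).
\]
Then $g$ is the metric of $\ddb\Phi$. If $v_1,\dots,v_{2n}$ is a $g$-orthonormal basis at a point, the Laplace--Beltrami operator there is $\Delta h=\sum_a\nabla^2h(v_a,v_a)$. For every constant vector $\xi$,
\begin{equation}\label{basic}
\Delta\Phi=4n,\qquad \Delta(\xi\cdot\nabla\Phi)=4\,\xi\cdot\nabla F,\qquad \Delta F=-R .
\end{equation}
For a function $h$ that is differentiable at $x$ we write
\[
D_h(x,y)=h(y)-h(x)-\nabla h(x)\cdot(y-x).
\]

\subsection{The potential of an AE K\"ahler metric}
Let $X$ be AE. We may assume $\tau<1$ in this subsection. The critical set $E$ of $\pi$ is a compact divisor, possibly empty, so $Z=\pi(E)$ is finite. The fibres of $\pi$ are connected. Hence $E=\pi^{-1}(Z)$, and $\pi$ identifies $X\setminus E$ with $\CC^n\setminus Z$.

The next lemma is an elementary case, for currents, of the weighted $\partial\overline\partial$-lemmas in \cite{CoH,Yao}.

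\begin{lem}\label{pot}
There is a plurisubharmonic function $\Phi=|z|^2+\varphi$ on $\CC^n$, smooth outside $Z$, with $\ddb\Phi=\pi_*\omega$ and $|\nabla^j\varphi|=O(|z|^{2-j-\tau})$ for $j=0,1,2$. It equals $-\infty$ on $Z$.
\end{lem}

\begin{proof}
The closed positive current $\pi_*\omega$ has a plurisubharmonic potential $\Phi_1$ on $\CC^n$. Write $\Delta_0\Phi_1-4n=\sigma_1+\sigma_2$, where $\sigma_1$ has compact support and $\sigma_2$ is smooth and vanishes on the unit ball. Let $\Gamma$ be the fundamental solution of $\Delta_0$, and set
\[
\varphi(z)=\Gamma*\sigma_1(z)+\int\big(\Gamma(y-z)-\Gamma(y)+z\cdot\nabla\Gamma(y)\big)\sigma_2(y)\,dy .
\]
By \eqref{decay} the integral converges and $\varphi=O(|z|^{2-\tau})$. Schauder estimates on balls of radius $|z|/2$ give the derivative bounds. The function $\Phi_1-|z|^2-\varphi$ is harmonic. The entries of its complex Hessian are harmonic and tend to zero at infinity, so they vanish. Thus $\Phi=|z|^2+\varphi$ is a potential of $\pi_*\omega$.

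The current $\ddb\pi^*\Phi-\omega$ is closed, of order zero and supported on $E$. By the support theorem and the Poincar\'e--Lelong formula \cite[Chapter III]{Dem}, near each point of $E$ we have
\begin{equation}\label{logs}
\pi^*\Phi=h+\sum_i a_i\log|s_i|^2 ,
\end{equation}
where $h$ is smooth, $a_i\geq0$, and the $s_i$ are reduced equations of the local branches of $E$. If $\Phi(p)>-\infty$ for some $p\in Z$, all $a_i$ vanish along $\pi^{-1}(p)$. Then $\pi^*\Phi$ is a smooth potential of $\omega$ which is constant on a divisor. This is impossible, since $n\geq2$.
\end{proof}

\begin{lem}\label{poles}
We have $f(x)\to\infty$ as $x\to Z$. There is a constant $C$ such that
\[
D_\Phi(x,y)\leq Cf(x)|x-y|^2
\]
for all $x\notin Z$ close to $Z$ and all $y\in\CC^n$.
\end{lem}

\begin{proof}
Work in a chart near a point of $E$, and let $\mathcal J=\det d\pi$. Then $f|\mathcal J|^2$ is smooth and positive, which gives the first claim. By Cramer's rule, $W_j=\mathcal J\,\partial/\partial z_j$ is a holomorphic vector field on the chart.

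At a smooth point of $E$ the map $d\pi$ kills $TE$, so it has rank at most one. If the rank is zero, then $W_j=0$. If it is one, then $W_j\in\ker d\pi=TE$. So $W_j$ is tangent to $E$, and the functions $W_js_i/s_i$ and $W_j\mathcal J/\mathcal J$ are holomorphic. By \eqref{logs}, $W_j\Phi$ and $W_jF$ extend smoothly across $E$. Substituting $\partial/\partial z_j=\mathcal J^{-1}W_j$, we obtain near $Z$
\[
|\nabla\Phi|+|\nabla F|\leq Cf^{1/2},\qquad|\nabla^2\Phi|\leq Cf .
\]
In particular $f^{-1/2}$, extended by zero on $Z$, is Lipschitz there.

Let $\varrho=cf(x)^{-1/2}\leq1$ with $c$ small. The ball $B(x,\varrho)$ avoids $Z$, and $f\leq4f(x)$ on it. This proves the lemma for $|x-y|\leq\varrho$, and shows that $\Phi\leq\Phi(x)+C$ on $B(x,\varrho)$.

The function $M(t)=\sup_{B(x,t)}\Phi$ is convex in $\log t$. Uniformly for $x$ near $Z$, we have $M(1)\geq-C$ and $M(t)\leq Ct^2$ for $t\geq1$. Hence $M(t)\leq M(\varrho)+C\log(t/\varrho)$ for $\varrho\leq t\leq1$, and so
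\[
M(t)\leq\Phi(x)+Ct^2/\varrho^2\qquad\text{for all }t\geq\varrho .
\]
Since also $|\nabla\Phi(x)|\,t\leq Ct^2/\varrho^2$ for $t\geq\varrho$, the lemma follows.
\end{proof}

\section{The Two-Point Lemma}

\subsection{Statement}
Fix $1<\alpha<2$ and $\epsilon>0$, and let
\begin{equation}\label{psi}
\psi(r)=r^2\exp\big(-\epsilon(r+r^\alpha)\big).
\end{equation}
The term $\epsilon r$ keeps extremal pairs off the diagonal. The term $\epsilon r^\alpha$ makes the maximum principle strict.

\begin{lem}\label{diag}
Let $\Phi$ be smooth near $x$ and let $\rho>0$. If $D_\Phi(x,y)\leq\rho\,\psi(|x-y|)$ for all $y$ near $x$, then $S(e,e)<\rho$ at $x$ for every Euclidean unit vector $e$.
\end{lem}

\begin{proof}
Adding the inequalities for $y=x\pm te$ gives $S(e,e)+O(t^2)\leq\rho(1-\epsilon t+o(t))$ as $t\downarrow0$.
\end{proof}

\begin{lem}\label{key}
There is a constant $\kappa=\kappa(\alpha)>0$ with the following property. Let $\Phi$ and $u$ be smooth on an open subset of $\CC^n$, with $\Phi$ strictly plurisubharmonic. Let $\beta\geq1$, and put
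\[
\rho=e^{\beta F+u},\qquad \mathcal K(x',y')=\rho(x')\,\psi(|x'-y'|)-D_\Phi(x',y').
\]
Let $x\neq y$ be two points, and write $x-y=re$ with $|e|=1$. Assume that
\begin{enumerate}
\item[(a)] $\epsilon(r^{2-\alpha}+r^\alpha)\leq\kappa$;
\item[(b)] $\mathcal K(x,y)=0$, and $\mathcal K\geq0$ near $(x,y)$;
\item[(c)] $\mathcal K(y,x)\geq0$, and $\mathcal K(x,y')\geq0$ for $y'$ near $x$.
\end{enumerate}
Then, with $\rho$, $R$, $\Delta u$ and $g$ evaluated at $x$,
\begin{equation}\label{keyineq}
\frac14\,\rho\,\psi(r)\,(\Delta u-\beta R)+\frac1\beta D_u(x,y)\;\geq\;\frac{\alpha-1}{12}\cdot\frac{\epsilon r^\alpha\rho}{g(e,e)} .
\end{equation}
\end{lem}

\subsection{Proof of Lemma \ref{key}}
Quantities without a subscript are evaluated at $x$ or at $r$. We write $\xi=x-y$.

\smallskip
\noindent\emph{Step 1: the modulus.}
Put $\eta=\epsilon r^\alpha$ and $\delta=\epsilon r+\eta$. By (a), $\eta\leq\kappa$ and $\delta^2\leq2\kappa\eta$. The constants in $O(\delta^2)$ below are absolute. Define
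\[
\mu=\frac{r\psi'}{2\psi},\qquad w=1-\mu,\qquad k=1-\frac{r\psi''}{\psi'},\qquad \ell=\frac{2r}{\psi'}-1 .
\]
From \eqref{psi} we find $w=(\epsilon r+\al\eta)/2$ and $k=2w+(\epsilon r+\alpha^2\eta)/(2\mu)$. Hence
\[
k\geq k_0:=\tfrac32\epsilon r+\tfrac12\alpha(2+\alpha)\eta,\qquad
0\leq\ell=\tfrac32\epsilon r+\tfrac12(2+\alpha)\eta+O(\delta^2),
\]
and therefore
\begin{equation}\label{gaps}
k_0-3w\geq\tfrac12(\alpha-1)\eta,\qquad k_0-\ell\geq\tfrac12(\alpha-1)\eta-O(\delta^2).
\end{equation}

We may divide $\Phi$ and $\rho$ by the same positive constant. This changes $u$ by a constant and leaves \eqref{keyineq} unchanged. So we assume $\rho\psi'=2r$. Then $\rho=1+\ell$ and $\rho\psi=r^2/\mu$. Put
\[
N=I-S,\qquad \nu=N(e,e),\qquad\gamma=g(e,e).
\]
By (c) and Lemma \ref{diag}, $N\geq-\ell I$. In particular $0<\gamma\leq1+\ell$.

\smallskip
\noindent\emph{Step 2: first derivatives.}
By (b), the gradients of $\mathcal K$ in $x$ and in $y$ vanish. This gives
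\begin{equation}\label{first}
r\,\nabla\log\rho=-2\mu Ne,\qquad \nabla\Phi(x)-\nabla\Phi(y)=2\xi .
\end{equation}
The second identity implies $D_\Phi(x,y)+D_\Phi(y,x)=2r^2$, so $D_\Phi(y,x)=(2\mu-1)\rho\psi$. By (c), $\rho(y)\geq(2\mu-1)\rho(x)$. Take logarithms and use the first identity in \eqref{first}. We get
\begin{equation}\label{Fy}
F(x)-F(y)-\xi\cdot\nabla F\leq\frac1\beta\big(D_u(x,y)+2\mu\nu-\log(1-2w)\big).
\end{equation}

\smallskip
\noindent\emph{Step 3: the frames.}
Let $V$ be the complex line spanned by $e$, and let $H$ be its $g$-orthogonal complement at $x$. Put $v_1=e/\sqrt\gamma$ and $v_2=Jv_1$. Choose a $g$-orthonormal basis $v_3,\dots,v_{2n}$ of $H$ with $v_{2j}=Jv_{2j-1}$. Let $O$ be a Euclidean orthogonal transformation of the real plane $V$, to be chosen later. Let $d:H\to V$ be the complex linear map
\[
d(v)=N(e,v)\,e-N(e,Jv)\,Je .
\]
Define
\[
d_a=(I-O)v_a\quad(a=1,2),\qquad d_a=d(v_a)\quad(a\geq3),\qquad v_a'=v_a-d_a .
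\]
We will move $x$ along $v_a$ and $y$ along $v_a'$.

Since $O$ is orthogonal and $d$ is complex linear,
\[
\tfrac12\sum_aS_y(v_a',v_a')=g_y(v_1,v_1)+\sum_{j=2}^ng_y(v_{2j-1}',v_{2j-1}').
\]
The complex frame $v_1,v_3',v_5',\dots$ has the same determinant as $v_1,v_3,v_5,\dots$, because $d$ takes values in $V$. The inequality of arithmetic and geometric means now gives
\begin{equation}\label{amgm}
\tfrac12\sum_aS_y(v_a',v_a')\geq n\,e^{(F(y)-F(x))/n}\geq n+F(y)-F(x).
\end{equation}

\smallskip
\noindent\emph{Step 4: second derivatives.}
Along $t\mapsto(x+tv_a,\,y+tv_a')$, at $t=0$, we have
\begin{align*}
(\rho\psi)''&=\psi\,\nabla^2\rho(v_a,v_a)+4r\,(v_a\cdot\nabla\log\rho)(e\cdot d_a)+2|d_a|^2-2k(e\cdot d_a)^2,\\
D_\Phi''&=2S_y(v_a',v_a')-2S(v_a,v_a)+4S(v_a,d_a)+\nabla^3\Phi(v_a,v_a,\xi).
\end{align*}
By (b), the first expression is at least the second. Sum over $a$, divide by $4$, and use \eqref{basic} and \eqref{first}. With $b_a=N(e,v_a)$ this gives
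\[
0\leq\tfrac14\rho\psi\,\Delta\log\rho+\Big(n-\tfrac12\sum_aS_y(v_a',v_a')-\xi\cdot\nabla F\Big)+\sum_aI_a,
\]
where
\[
I_a=\mu b_a^2-2\mu b_a(e\cdot d_a)+\tfrac12|d_a|^2-\tfrac k2(e\cdot d_a)^2-S(v_a,d_a).
\]

For $a\geq3$ we have $e\cdot d_a=b_a$. Moreover
\[
\sum_{a\geq3}|d_a|^2=2\sum_{a\geq3}b_a^2,\qquad \sum_{a\geq3}S(v_a,d_a)=\sum_{a\geq3}g(v_a,d_a)=0 ,
\]
since $d$ is complex linear and $H$ is $g$-orthogonal to $V$. Therefore
\[
\sum_{a\geq3}I_a=\Big(w-\frac k2\Big)\sum_{a\geq3}b_a^2\leq0 .
\]
Put $s=1/\beta\in(0,1]$. Together with \eqref{Fy} and \eqref{amgm}, we obtain
\begin{equation}\label{almost}
0\leq\tfrac14\rho\psi\,(\Delta u-\beta R)+sD_u(x,y)+\frac{Q(O)}{\gamma},
\end{equation}
where $Q(O)=\gamma(I_1+I_2)+s\gamma\big(2\mu\nu-\log(1-2w)\big)$.

\smallskip
\noindent\emph{Step 5: the choice of $O$.}
Let $A$ be the restriction of the form $N$ to $V$, viewed as a symmetric $2\times2$ matrix. Then
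\[
\tr A=2-2\gamma,\qquad |Ae|^2=\nu\tr A-\det A .
\]
For orthogonal $O$ we have $\frac12|I-O|^2=\tr(I-O)$ and $|(I-O)^Te|^2=2(1-e\cdot Oe)$. Hence
\[
\gamma(I_1+I_2)=\mu|Ae|^2-2\mu\,e\cdot(I-O)Ae-k(1-e\cdot Oe)+\tr\big(A(I-O)\big).
\]
This expression is affine in $O$. So \eqref{almost} also holds, with the same formula for $Q$, when $O$ is a convex combination of orthogonal matrices.

Let $\lambda_-\leq\lambda_+$ be the eigenvalues of $A$. Let $c$ be a unit eigenvector for $\lambda_-$, and put $p=(c\cdot e)^2\in[0,1]$. For $0\leq\theta\leq2$, the matrix
\[
O=(I-2ee^T)(I-\theta cc^T)
\]
is such a convex combination. With $\tilde\nu=\nu-\theta p\lambda_-=(1-\theta)p\lambda_-+(1-p)\lambda_+$, it satisfies
\[
e\cdot OAe=-\tilde\nu,\qquad e\cdot Oe=\theta p-1,\qquad\tr\big(A(I-O)\big)=\theta\lambda_-+2\tilde\nu .
\]
Substituting, we find
\begin{equation}\label{Q}
Q=-\mu\lambda_-\lambda_++\theta\lambda_-+2w\tilde\nu-k(2-\theta p)-2\mu(1-s)\gamma\nu-s\gamma\log(1-2w).
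\end{equation}

Suppose first that $\lambda_-\geq0$, and take $\theta=0$. Then $0\leq\nu\leq2-2\gamma$, and
\[
Q\leq4w(1-\gamma)-2k_0+2w\gamma+O(\delta^2)\leq-2(k_0-3w)+O(\delta^2).
\]

Suppose next that $\lambda_-<0$, and take $\theta=4/3$. Now $|\lambda_-|\leq\ell$, $\lambda_+=2-2\gamma+|\lambda_-|$ and $\nu\geq\lambda_-$. The six terms of \eqref{Q} are at most, in order and up to $O(\delta^2)$,
\[
2|\lambda_-|(1-\gamma),\quad-\tfrac43|\lambda_-|,\quad4w(1-p),\quad-\tfrac23k_0-\tfrac43k_0(1-p),\quad2(1-s)\gamma|\lambda_-|,\quad2ws\gamma .
\]
The multiples of $1-p$ have a nonpositive sum, because $k_0\geq3w$. Put $\vartheta=\min(s\gamma,1)$, so that $s\gamma=\vartheta+O(\delta)$. Then
\begin{align*}
Q&\leq|\lambda_-|\big(\tfrac23-2\vartheta\big)+2w\vartheta-\tfrac23k_0+O(\delta^2)\\
&\leq-\tfrac23\big((1-\vartheta)(k_0-\ell)+\vartheta(k_0-3w)\big)+O(\delta^2).
\end{align*}

In both cases \eqref{gaps} gives $Q\leq-\frac13(\alpha-1)\eta+O(\delta^2)$. Recall that $\delta^2\leq2\kappa\eta$. For small $\kappa$ we get $Q\leq-\frac16(\alpha-1)\eta$ and $\rho=1+\ell\leq2$. Then \eqref{almost} implies \eqref{keyineq}. \qed

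\section{The Schwarz Lemma on AE K\"ahler Manifolds}

\subsection{The two-point estimate}
Theorem \ref{A} follows from a stronger statement about the potential.

\begin{thm}\label{twopoint}
Let $X$ be an AE K\"ahler manifold with $R\geq0$, and let $\Phi$ be the potential of Lemma \ref{pot}. Then $f\geq1$, and for all $x\in\CC^n\setminus Z$ and $y\in\CC^n$,
\[
\Phi(y)\leq\Phi(x)+\nabla\Phi(x)\cdot(y-x)+f(x)|y-x|^2 .
\]
\end{thm}

\begin{proof}
The function $F=\log f$ is superharmonic on $\CC^n\setminus Z$. It tends to $+\infty$ at $Z$ and to $0$ at infinity. So $f\geq1$.

Fix $\beta>1$. For $x\notin Z$ and $y\neq x$, put
\[
q(x,y)=\frac{D_\Phi(x,y)}{f(x)^\beta|x-y|^2}=\frac{|x-y|^2+D_\varphi(x,y)}{f(x)^\beta|x-y|^2}.
\]
It suffices to show that $q\leq1$, since we can then let $\beta\downarrow1$. Suppose that $q(x_0,y_0)>1+2\delta$ for some pair and some $\delta>0$.

We first show that $q\leq1+\delta$ outside a compact set of pairs.
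\begin{enumerate}
\item[(1)] If $x$ is close to $Z$, then $q\leq Cf(x)^{1-\beta}\leq1$ for all $y$, by Lemma \ref{poles}.
\item[(2)] If $|x|$ is large, then $D_\varphi(x,y)\leq\delta|x-y|^2$ for all $y$. For $|x-y|\leq|x|/2$ this follows from the decay of $\nabla^2\varphi$. Otherwise $|x|,|y|\leq3|x-y|$, and Lemma \ref{pot} gives $D_\varphi(x,y)\leq C|x-y|^{2-\tau}$.
\item[(3)] The remaining points $x$ lie in a compact subset of $\CC^n\setminus Z$. For them $D_\varphi(x,y)\leq\delta|x-y|^2$ when $|y|$ is large, and $D_\Phi(x,y)\to-\infty$ as $y\to Z$, uniformly in $x$.
\end{enumerate}
So there is a compact set $\mathcal C\subset\CC^n\setminus Z$ such that $q\leq1+\delta$ outside $\mathcal C\times\mathcal C$. Choose an open ball $B\supset\mathcal C$.

Take $\alpha=3/2$ in \eqref{psi}. Choose $\epsilon$ so small that, for $0<r\leq\operatorname{diam}B$, condition (a) of Lemma \ref{key} holds and $(1+\delta)r^2\leq(1+2\delta)\psi(r)$. Let
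\[
\lambda=\sup\Big\{\frac{D_\Phi(x,y)}{f(x)^\beta\psi(|x-y|)}\;:\;x,y\in B\setminus Z,\ x\neq y\Big\}.
\]
Then $1+2\delta<\lambda<\infty$, and a maximizing sequence lies eventually in $\mathcal C\times\mathcal C$. If it converged to a point $(x,x)$ of the diagonal, we would have $S(e,e)=\lambda f(x)^\beta$ at $x$ for some unit vector $e$. This contradicts Lemma \ref{diag}. So the supremum is attained at a pair $x\neq y$ in $\mathcal C$.

Lemma \ref{key} applies to this pair with the constant function $u=\log\lambda$. The left side of \eqref{keyineq} is nonpositive because $R\geq0$, and the right side is positive. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{A}}
Letting $y\to x$ in Theorem \ref{twopoint} gives $S\leq fI$, and hence $g\leq fg_0$ on $\CC^n\setminus Z$. Let $\lambda_1\leq\dots\leq\lambda_n$ be the eigenvalues of $\omega$ with respect to $\omega_0$. Their product is $f$, and $\lambda_n\leq f$. So every product of $n-1$ of them is at least $1$. This is the inequality $\omega^{n-1}\geq\pi^*\omega_0^{n-1}$, and it extends across $E$ by continuity.

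On a real subspace of dimension $2n-2$, $2n-1$ or $2n$, the ratio of the volume elements of $g$ and $g_0$ is at least $\lambda_1\cdots\lambda_{n-1}$, $\lambda_1\cdots\lambda_{n-1}\sqrt{\lambda_n}$ or $f$, respectively. All three are at least $1$, since $\lambda_n\geq f^{1/n}\geq1$. For $n=2$ we have $\lambda_1\geq1$, so $\pi$ does not increase lengths. \qed

\begin{ex}\label{sharp}
For the Burns metric $\lambda_1=1$ on all of $\CC^2\setminus\{0\}$. Now let $n\geq3$, and consider a scalar-flat AE K\"ahler metric of positive mass, such as that of Simanca \cite{Si}. By the expansion theorem of Yao \cite[Theorem D]{Yao},
\[
\omega=\ddb\big(|z|^2-c|z|^{4-2n}\big)+o(|z|^{2-2n})\qquad\text{with }c>0 .
\]
Put $\varsigma=(n-2)c|z|^{2-2n}$. Up to $o(\varsigma)$, the radial eigenvalue is $1-(n-2)\varsigma$ and the other eigenvalues are $1+\varsigma$. So the radial direction is shortened. On a real $j$-plane containing the radial complex line, the ratio of volume elements is
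\[
1-\Big(n-1-\frac j2\Big)\varsigma+o(\varsigma).
\]
Thus Theorem \ref{A} fails in every real dimension $1\leq j<2n-2$.

The theorem also fails if $\CC^n$ is replaced by a quotient singularity. The Eguchi--Hanson metric over $\CC^2/\{\pm1\}$ has $f\equiv1$ and is not flat.
\end{ex}

\section{The Second Order Estimate on Compact K\"ahler Manifolds}

\subsection{Proof of Theorem \ref{B} (i)}
Normalize $\sup\varphi=0$. The positive constants $c$ and $C$ below depend only on the data listed in the theorem.

The lower bound for $f$ is obtained as in \cite{CC1}. We have $\Delta\log f\leq K+C\tr_\omega\omega_0$ and $\Delta\varphi=4(n-\tr_\omega\omega_0)$. At a minimum of $\log f+A_0\varphi$, with $A_0$ large, this gives $\tr_\omega\omega_0\leq C$ and hence $f\geq c$. Since $\varphi$ is bounded, $f\geq c$ everywhere.

Cover $X$ by finitely many holomorphic charts $z_i:U_i\to B_4\subset\CC^n$, such that the sets $z_i^{-1}(B_1)$ still cover. On $U_i$ write $\omega_0=\ddb\Phi_{0,i}$. Put $\Phi_i=\Phi_{0,i}+\varphi$, and let $F_i$ be the logarithm of the determinant of its complex Hessian in the chart. On $B_3$ we have $|\Phi_i|\leq C$ and $|F_i-\log f|\leq C$.

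Take $\alpha=2-2/\beta\in(1,2)$ and $\epsilon=1$ in \eqref{psi}. Fix $r_0\leq1/2$ so small that (a) of Lemma \ref{key} holds and $\psi(r)\geq r^2/2$ for $r\leq r_0$. For $x\in\overline B_2$ define
\[
\Theta_i(x)=\sup_{0<|x-y|\leq r_0}\frac{D_{\Phi_i}(x,y)}{\psi(|x-y|)} .
\]
The quotient extends continuously to $y=x$ in polar coordinates, so $\Theta_i$ is continuous. It bounds the eigenvalues of $\frac12\nabla^2\Phi_i$ from above. In particular $\Theta_i\geq e^{F_i/n}\geq c$.

\begin{lem}\label{compare}
On $\overline B_2$ we have $|\nabla\Phi_i|\leq C\Theta_i^{1/2}$. If a point lies in $z_i^{-1}(\overline B_2)\cap z_j^{-1}(\overline B_1)$, then $\Theta_i\leq C\Theta_j$ at that point.
\end{lem}

\begin{proof}
Move from $x$ a distance $t\leq r_0$ in the direction of $-\nabla\Phi_i(x)$. Since $\Phi_i$ is bounded, $t|\nabla\Phi_i(x)|\leq C+\Theta_i(x)t^2$. The choice $t=\min(r_0,\Theta_i^{-1/2})$ gives the first claim.

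For the second, let $r=|z_i(x)-z_i(y)|$. There is a fixed $r_1\in(0,r_0]$ such that $r\leq r_1$ implies $y\in U_j$ and $|z_j(x)-z_j(y)|\leq\min(r_0,Cr)$. The transition map and the function $\Phi_i-\Phi_j$ do not depend on $\varphi$, and they are bounded in $C^2$ there. Hence, for $r\leq r_1$,
\[
D_{\Phi_i}(x,y)\leq D_{\Phi_j}(x,y)+C\big(1+|\nabla\Phi_j(x)|\big)r^2\leq C\Theta_j(x)r^2 .
\]
For $r_1\leq r\leq r_0$ we have $D_{\Phi_i}(x,y)\leq C(1+|\nabla\Phi_j(x)|)\leq C\Theta_j(x)r^2$.
\end{proof}

Consider on $\overline B_2$ the functions
\[
G_i=\Theta_i\exp\big(-\beta F_i-M|z_i|^2-A_1\varphi\big).
\]
By Lemma \ref{compare} we can fix $M$, independently of $A_1$, so that $G_i\leq G_j/2$ at any point where $3/2\leq|z_i|\leq2$ and $|z_j|\leq1$. We then fix $A_1$ so that
\begin{equation}\label{barrier}
\Delta\big(M|z_i|^2+A_1\varphi\big)\leq4nA_1-\tr_\omega\omega_0\qquad\text{on }B_3\text{, for all }i .
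\end{equation}
Let $\lambda$ be the maximum of all the $G_i$. By the choice of $M$, it is attained in some chart at a point $x$ with $|x|<3/2$. We work in this chart and drop the index. Put
\[
u=M|z|^2+A_1\varphi+\log\lambda,\qquad\rho=e^{\beta F+u}.
\]
Then $\Theta\leq\rho$ on $\overline B_2$, with equality at $x$. We claim that
\begin{equation}\label{claim}
\rho(x)\leq Cf(x)^\beta .
\end{equation}

By Lemma \ref{diag}, the supremum that defines $\Theta(x)$ is attained at a point $y=x-re$ with $0<r\leq r_0$ and $|e|=1$. By Lemma \ref{compare},
\[
\tfrac12\rho r^2\leq D_\Phi(x,y)\leq C+C\rho^{1/2}r,\qquad\text{so}\qquad\rho r^2\leq C .
\]
If $r=r_0$, then $\rho(x)\leq C$, and \eqref{claim} follows from $f\geq c$.

If $r<r_0$, all hypotheses of Lemma \ref{key} hold, because $x,y\in B_2$. Since $\rho\geq c$,
\[
D_u(x,y)=Mr^2+A_1\big(D_\Phi(x,y)-D_{\Phi_0}(x,y)\big)\leq C\rho r^2 .
\]
Insert this, \eqref{barrier} and $R\geq-K$ into \eqref{keyineq}, and divide by $\rho r^2$. The result is
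\[
\tr_\omega\omega_0+\frac{r^{\alpha-2}}{g(e,e)}\leq C\qquad\text{at }x .
\]
The bound on the first term shows that all eigenvalues of $\omega$ are at least $c$. So the largest one is at most $Cf(x)$. The bound on the second term then gives
\[
\rho^{1/\beta}=\rho^{(2-\alpha)/2}\leq Cr^{\alpha-2}\leq Cg(e,e)\leq Cf(x).
\]
This proves \eqref{claim}.

It follows that $\lambda\leq C$. Hence $\Theta_i\leq Cf^\beta$ on $\overline B_2$ in every chart, which bounds $S=\frac12\nabla^2\Phi_i$ from above. Since $S(v,v)>-S(Jv,Jv)$ for $v\neq0$, it is bounded from below as well. Together with the gradient bound in Lemma \ref{compare}, this gives $|\nabla_0^2\varphi|\leq Cf^\beta$. \qed

\subsection{Proof of Theorem \ref{B} (ii)}
By the uniform estimate for the complex Monge--Amp\`ere equation \cite{Yau,Ko}, $\osc\varphi$ is bounded in terms of $(X,\omega_0)$ and $\sup f$. Part (i) with $\beta=3$ gives $|\nabla_0^2\varphi|\leq C$ and $f\geq c$. So $\omega\leq C\omega_0$, and the lower bound for $f$ gives $\omega\geq c\,\omega_0$. \qed

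\begin{rem}
After enlarging $A_0$ and $A_1$, the same proof works under the weaker assumption $R\geq-K(1+\tr_\omega\omega_0)$. This covers twisted scalar curvature equations such as those in \cite{CC2}.
\end{rem}

\section{The Mass and the Size of the Non-Euclidean Region}

We finish with the proof of Theorem \ref{C}. As in \cite{HL,Yao}, the mass is the flux of $F=\log f$. In the present coordinates this can be seen directly. The tensor $h=g-g_0$ is $J$-invariant and its associated form is closed, so $h_{ij,i}=\frac12h_{ii,j}$. Also $\partial_jF=\frac12h_{ii,j}+O(|z|^{-2\tau-1})$. Since $\tau>n-1$, formula \eqref{mass} becomes
\begin{equation}\label{flux}
\lim_{r\to\infty}\int_{|z|=r}(-\partial_{\mathbf n}F)\,dA_g=2(2n-1)|S^{2n-1}|\,\m ,
\end{equation}
where $\mathbf n$ is the outward unit normal for $g$.

\begin{proof}[Proof of Theorem \ref{C}]
Let $\Omega_t=\{F\geq t\}\cup Z$. This set is compact. Outside it, Theorem \ref{A} gives
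\[
\lambda_n\leq f\leq e^t,\qquad\lambda_1\geq f\lambda_n^{1-n}\geq f^{2-n}\geq e^{-(n-2)t}.
\]

It remains to bound the volume of $\Omega_t$. Multiply $\Delta F\leq0$ by $(t-F)_+$, which vanishes near $Z$, and integrate by parts. By \eqref{flux},
\[
\int_{\{F<t\}}|dF|_g^2\,dV_g\leq2(2n-1)|S^{2n-1}|\,\m\,t .
\]
Since $g\leq fg_0$ and $dV_g=f\,dV_0$, we have $|dF|_g^2\,dV_g\geq|dF|_{g_0}^2\,dV_0$. So the Lipschitz function $\min(F,t)/t$ has Euclidean Dirichlet energy at most $2(2n-1)|S^{2n-1}|\,\m/t$. It equals $1$ on $\Omega_t$ and tends to $0$ at infinity.

Let $\varrho$ be the radius of the ball with the same volume as $\Omega_t$. Among sets of given volume, balls have the least capacity \cite{PS}. So the energy is at least $(2n-2)|S^{2n-1}|\varrho^{2n-2}$. Comparing the two bounds proves the theorem.
\end{proof}

\begin{ex}
For the Burns metric $\m=1/3$ and $\lambda_2=1+|z|^{-2}$. The inequality $\omega\leq e^t\omega_0$ fails exactly where $|z|^2<(e^t-1)^{-1}$. Theorem \ref{C} allows a ball with squared radius $1/t$, so its constant is attained in the limit $t\to0$.

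The same holds for $n\geq3$ and the metrics of Example \ref{sharp}. There both $F$ and $\lambda_n-1$ equal $\varsigma+o(\varsigma)$. Since $F$ is harmonic near infinity, \eqref{flux} gives $\varsigma=\frac{2n-1}{n-1}\,\m\,|z|^{2-2n}$.
\end{ex}

\end{document}
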